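\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{The spectral gap of random regular subgraphs of expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be a $D$-regular graph on $n$ vertices with normalized spectral gap $\gamma$, and let $G$ be a uniformly random $d$-regular spanning subgraph of $H$, where $d\le D/2$. We show that
$\|A_G-\frac dD A_H\|=(2+o(1))\sqrt{d(D-d)/D}$
asymptotically almost surely, provided that $\gamma^3 d\log(D/d)\gg\log n$. For $H=K_n$ this condition only says that $d\to\infty$, and the conclusion is Vu's conjecture on the second eigenvalue of random regular graphs, established by Bauerschmidt, Huang, Knowles and Yau, by Sarid, and by He. For fixed $\gamma$ our range of degrees is optimal up to a constant factor. Without an assumption on $\gamma$ the statement is false, even if $A_G$ is centred at its mean. The proof combines the trace method with a sign-reversing involution built from long alternating walks.
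\end{abstract}

\section{Introduction}

A \emph{$d$-factor} of a graph $H$ is a spanning $d$-regular subgraph. The random regular graph $G_{n,d}$ is a uniformly chosen $d$-factor of $K_n$. We ask what remains of its spectral behaviour when $K_n$ is replaced by another regular host graph.

Let $\lambda(G_{n,d})$ be the largest absolute value of a nontrivial adjacency eigenvalue. For fixed $d\ge3$, Friedman \cite{Fri08} proved that $\lambda(G_{n,d})=2\sqrt{d-1}+o(1)$ asymptotically almost surely (a.a.s.). For $1\ll d\le n/2$, Vu \cite{Vu} conjectured that a.a.s.
\begin{equation}\label{vu}
\lambda(G_{n,d})=(2+o(1))\sqrt{d(n-d)/n}.
\end{equation}
The order of magnitude was established in \cite{BFSU,CGJ,TY}. The constant was obtained by Bauerschmidt, Huang, Knowles and Yau \cite{BHKY} for $d\ll n^{2/3}$, and by Sarid \cite{Sarid} for $\log^{10}n\ll d\le cn$ with a small constant $c$. Together these give Sarid's main theorem, which is \eqref{vu} for $1\ll d\le cn$. He \cite{He} then treated $n^{2/3+\eps}\le d\le n/2$, completing the conjecture. Tracy--Widom fluctuations are known as well in several ranges of $d$ \cite{BHKY,He,HY,HMY}.

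These proofs depend on the host being complete. The Green function arguments use short switchings and invariance under permutations of the vertices. Sarid's trace computation uses the recursions of Liebenau and Wormald \cite{LW}, with only a few pairs of vertices forbidden. A general host may have no symmetries and no short cycles.

For other hosts, Gao, Isaev and McKay \cite{GIM} estimated edge probabilities in random factors of pseudorandom graphs, and Granet and Joos \cite{GJ} studied random perfect matchings in robust expanders. Sharp norm bounds are available for the simpler model in which the edges of $H$ are kept independently and the expected degree is much larger than $\log n$ \cite{BBK,LHY}. We prove the sharp bound for uniform factors of growing degree.

\subsection{Our results}

Throughout, $H$ is a connected simple $D$-regular graph on $[n]$ that has a $d$-factor, $G$ is a uniformly random $d$-factor of $H$, and all parameters may depend on $n$. We write $f\ll g$ for $f=o(g)$. The \emph{trivial} eigenvalues of $H$ are $D$ and, if $H$ is bipartite, $-D$. We denote by $\lambda(H)$ and $\lambda(G)$ the norms of the adjacency matrices $A_H$ and $A_G$ on the orthogonal complement of the corresponding eigenvectors. Put
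\[
\gamma=1-\frac{\lambda(H)}D,\qquad p=\frac dD,\qquad \kappa=p(1-p),\qquad \sigma=\sqrt{D\kappa},\qquad X=A_G-pA_H .
\]
Replacing $G$ by $H\setminus G$ changes $X$ to $-X$, so we always assume $d\le D/2$. Then $d/2\le\sigma^2\le d$, and every row of $X$ has Euclidean norm exactly $\sigma$.

\begin{theorem}\label{main}
If $\gamma^3d\log(D/d)\gg\log n$, then a.a.s.
\[
\|A_G-pA_H\|=(2+o(1))\sqrt{d(D-d)/D}.
\]
Consequently $|\lambda(G)-2\sigma|\le p\lambda(H)+o(\sigma)$ a.a.s.
\end{theorem}

We make three remarks.
\begin{enumerate}
\item If $\gamma$ is bounded below and $D\ge n^{c}$, the hypothesis is just $d\to\infty$. In particular $H=K_n$ gives \eqref{vu} in its whole range, with a single proof. The theorem equally covers all $d\to\infty$ in every regular host of degree at least $(1/2+c)n$.
\item If $\gamma$ is bounded below and $d\asymp D$, the hypothesis is $d\gg\log n$. The host may be sparse and may have large girth.
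\item If $\lambda(H)\ll D/\sqrt d$, then $\lambda(G)=(2+o(1))\sigma$. For example, if $H$ is Ramanujan, $d\ll D$ and $d\log(D/d)\gg\log n$, then almost every $d$-factor of $H$ has $\lambda(G)=(2+o(1))\sqrt d$.
\end{enumerate}

One might hope for the same conclusion for all growing $d$, or for all regular hosts. Both extensions are false.

\begin{theorem}\label{sharp}
(a) Suppose that $\gamma$ is bounded away from $0$, that $d\to\infty$ and $dD\gg\log n$, and that $d\log(D/d)\le\frac1{20}\log n$. If $H$ contains $n^{1-o(1)}$ vertex-disjoint cliques on $\lceil4\sqrt d\rceil+1$ vertices, then $\|X\|\ge2\sqrt2\,\sigma$ a.a.s. Such hosts exist for every large $D\equiv3\pmod 4$.

(b) For every large even $d$ and every even $D\ge2d$, there is a connected $D$-regular graph on at most $D^{13}$ vertices which has $d$-factors, all of which satisfy $\|X\|\ge2.2\,\sigma$. When $D=2d$ we have $X=A_G-\E A_G$.
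\end{theorem}

Thus, for fixed $\gamma$, the degree condition in Theorem \ref{main} has the right order. We do not determine the constant in this threshold, the best exponent of $\gamma$, or the asymptotic value of $\lambda(G)$ when $p\lambda(H)$ is comparable to $\sigma$.

The upper bound in Theorem \ref{main} comes from the trace method, applied to the \emph{nonbacktracking matrix} $\mathcal N$ of $X$. This matrix is indexed by $[n]^2$, with entries $\mathcal N_{(u,v),(v',w)}=X_{vw}\one_{v=v'}\one_{u\ne w}$. Write $\rho(\mathcal N)$ for its spectral radius. Benaych-Georges, Bordenave and Knowles \cite[Theorem 2.2]{BBK} proved that every Hermitian matrix $X$ with maximal row norm $\sigma$ satisfies
\begin{equation}\label{IB}
\|X\|\le\sigma f\big(\rho(\mathcal N)/\sigma\big)+7\max_{u,v}|X_{uv}|,
\end{equation}
where $f(x)=2$ for $x\le1$ and $f(x)=x+1/x$ for $x\ge1$. Since $\rho(\mathcal N)^k\le\|\mathcal N^{k/2}\|_F^2$ for even $k$, the upper bound will follow from the next estimate.

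\begin{theorem}\label{trace}
Let $k\le\log^2n$ be even, with $\log n\ll k\ll\gamma^3d\log(D/d)$. Then
\[
\E\|\mathcal N^{k/2}\|_F^2\le\big((1+o(1))\sigma\big)^k .
\]
\end{theorem}

As in \cite{Sarid}, the main difficulty lies in walks with edges that are traversed only once. Each such edge must gain a factor $1/\sigma$ through cancellation, and we cannot afford to lose a constant per edge. That the main term comes from pairs of adjacent edges is already visible in \cite{Sarid}; see also \cite{SS} for dense regular graphs.

We obtain the cancellation without estimating individual probabilities. To each such edge we attach a long random walk that alternates between $G$ and $H\setminus G$ and returns to the edge. Switching along this walk reverses the sign of the product, unless the walk meets itself or something else. Long alternating switchings were used in \cite{GIM}, and were counted by means of random walk mixing in \cite{GJ}. Here we use many of them at once, and show that only their collisions contribute.

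Section \ref{prelim} studies alternating walks. Section \ref{contribution} bounds the contribution of one walk to the trace. Section \ref{enumeration} sums these bounds and proves Theorems \ref{trace} and \ref{main}. Section \ref{examples} proves Theorem \ref{sharp}.

\section{Preliminaries}\label{prelim}

Fix $\eps\in(0,1/2)$. The letter $C$ denotes a constant that may change between occurrences and depends only on $\eps$, never on $\gamma$. We assume that $n$ is large, and all error terms are uniform in the factors and subgraphs considered. For an integer $\ell\ge20\gamma^{-1}\log n$, put
\[
\Lambda=\frac1{\gamma^2D}+\frac{\ell^2}n,\qquad \eta=n\exp(-\gamma\ell/4).
\]

\subsection{Alternating Walks}

Fix a $d$-factor $G$. Call its edges \emph{red} and the other edges of $H$ \emph{blue}. Put $b=D-d$, $R=A_G/d$ and $B=(A_H-A_G)/b$. We write $T,T'$ for $R,B$ in either order, and $c,c'$ for the corresponding degrees. Thus $c,c'\ge d$ and $cc'\ge dD/2$.

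A \emph{side} is a class of the bipartition if $H$ is bipartite, and is $[n]$ otherwise. Its size is $n_0\ge n/2$. The orthogonal projection $J$ onto the trivial eigenvectors has $J(x,y)=1/n_0$ if $x,y$ are on the same side, and $J(x,y)=0$ otherwise. Let $Q=TT'$ and $K=(I+Q)/2$, and note that $QJ=JQ=J$.

\begin{lemma}\label{gap}
For every $d$-factor, $\|K-J\|\le1-\gamma/4$, and $\|(I-\beta Q)^{-1}x\|_2\le\|x\|_2/\gamma$ for $x\in\ker J$ and $0\le\beta<1$.
\end{lemma}

\begin{proof}
Let $x\in\ker J$ be a unit vector and $t=\langle x,Qx\rangle=\langle Rx,Bx\rangle$. Suppose that $t>0$. Since $R$ and $B$ are contractions, $t\le\|Rx\|_2\le1$ and $t\le\|Bx\|_2\le1$. As $A_H/D=pR+(1-p)B$,
\[
(1-\gamma)^2\ge p^2t^2+(1-p)^2t^2+2p(1-p)t\ge t^2 .
\]
So $t\le1-\gamma$ in all cases. Hence $\|Kx\|_2^2\le(1+t)/2\le1-\gamma/2$ and $\langle x,(I-\beta Q)x\rangle\ge\gamma$.
\end{proof}

In particular, $|n_0K^j(x,y)-1|\le\eta$ if $j\ge\ell$ and $x,y$ are on the same side.

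A \emph{free walk} starts at a given vertex with a given colour and makes $4\ell+3$ steps of alternating colours. Each step is uniform among the incident edges of the required colour.

\begin{lemma}\label{free}
Let $\phi(f)$ be the expected number of steps of a free walk, other than the first, that use the edge $f$. Then $\max_f\phi(f)\le C\Lambda/d$ and $\sum_f\phi(f)^2\le C\Lambda/d$.
\end{lemma}

\begin{proof}
Consider the edges of the colour with matrix $T$. Let $\theta(y)$ be the expected number of non-first steps of this colour that leave $y$, so that $\phi(yz)=(\theta(y)+\theta(z))/c$. Each of these steps is preceded by a step of the other colour. Hence, for some probability vector $\nu$ and $\beta=1-1/(8\ell)$, we have entrywise
\[
\theta\le\sum_{s=0}^{4\ell}(T'T)^sT'\nu\le2\xi,\qquad\text{where }\xi=(I-\beta T'T)^{-1}T'\nu .
\]
Both $\|T'\nu\|_\infty$ and $\|T'\nu\|_2^2$ are at most $1/c'$. By Lemma \ref{gap}, $\xi=8\ell JT'\nu+\xi'$ with $\|\xi'\|_2\le1/(\gamma\sqrt{c'})$, and the entries of $JT'\nu$ lie in $[0,2/n]$. Therefore $\|\xi\|_2^2\le C(\ell^2/n+1/(\gamma^2c'))$. Also $\xi=T'\nu+\beta T'T\xi$, and the rows of $T'$ have norm $1/\sqrt{c'}$, so $\|\xi\|_\infty\le C(\ell/n+1/(\gamma c'))$. On this colour class, $\max\phi\le2\|\theta\|_\infty/c$ and $\sum\phi^2\le2\|\theta\|_2^2/c$. The bounds follow from $c\ge d$ and $cc'\ge dD/2$.
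\end{proof}

\subsection{Switchings}

Fix an orientation of each edge $e=uv$ of $H$. A \emph{detour} of $e$ is an alternating walk $\omega$ from $u$ to $v$ of length $2L+5$, where $0\le L\le3\ell$, whose first and last edges have the colour opposite to that of $e$. These two are its \emph{end edges}, and the others are its \emph{inner edges}. We write $\bar\omega$ for the closed alternating walk formed by $\omega$ and $e$. A detour with $r$ red steps and $r'$ blue steps has \emph{weight}
\[
\mu(\omega)=n_0\,2^{-3\ell}\binom{3\ell}{L}d^{-r}b^{-r'} .
\]
If $T$ is the matrix of the colour of $e$, the total weight of its detours is
\begin{equation}\label{total}
n_0\,(T'TT'K^{3\ell}TT')(u,v).
\end{equation}

\begin{lemma}\label{detour}
The following hold for every $d$-factor $G$ and every edge $e$.
\begin{enumerate}
\item[(a)] Each of the $c'^2$ possible pairs of end edges has total weight $(1\pm\eta)/c'^2$.
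\item[(b)] Let $\psi_e(f)$ be the total weight of the detours that have $f$ as an inner edge. Then $\max_f\psi_e(f)\le C\Lambda/d$, $\sum_f\psi_e(f)^2\le C\Lambda/d$, and $\sum_f\psi_e(f)\le C\ell$.
\item[(c)] The detours for which $\bar\omega$ repeats an edge have total weight at most $C\ell\Lambda/d$.
\item[(d)] If $\bar\omega$ repeats no edge, then exchanging the colours on $\bar\omega$ gives a $d$-factor in which $\omega$ is again a detour of $e$. This \emph{switching} reverses the sign of $X_e$ and preserves $|X_e|\mu(\omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{total} and the estimate on $K^{3\ell}$. For (d), the degrees are preserved because $\bar\omega$ is closed and alternating. If $e$ is red, then $|X_e|=b/D$, $r=L+2$ and $r'=L+3$. If $e$ is blue, then $|X_e|=d/D$, $r=L+3$ and $r'=L+2$. In both cases $|X_e|d^{-r}b^{-r'}=(db)^{-L-2}/D$.

For (b) and (c), write $K^{3\ell}=K^\ell K^\ell K^\ell$ in \eqref{total}. This cuts the middle of the detour into three blocks of lengths $2L_1,2L_2,2L_3$, with weights $2^{-\ell}\binom\ell{L_i}$. Summing over one block, with everything else fixed, gives a factor $n_0K^\ell(x,y)\le2$. What remains are initial segments of two independent free walks, from $u$ and from $v$, weighted by their probabilities. Any two steps of the detour avoid some block. So, up to a factor $6$, it suffices to bound the corresponding events for two independent free walks.

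The first two bounds in (b) now follow from Lemma \ref{free}, and the third holds because detours have $O(\ell)$ edges. For (c), the case in which $e$ is an inner edge is covered by (b). If steps $s<t$ of one free walk use the same edge, then $t\ge s+2$ because of the colours. We apply Lemma \ref{free} to the walk restarted after step $s$, and sum over $s$. If the two walks share an edge, it is not the first step of both, since $e$ has the wrong colour. We condition on one walk and apply Lemma \ref{free} to the other. Each case has probability at most $C\ell\Lambda/d$.
\end{proof}

From now until the end of Section \ref{enumeration}, let $k$ be as in Theorem \ref{trace} and take $\ell=\lceil20k\gamma^{-1}\log d\rceil$. Since $\log(D/d)\le\log n$ and $d\log(D/d)\le D$, we have $\gamma^3d\to\infty$ and $k\ll\gamma^3D$. In particular $\gamma^{-1}\le d^{1/3}\le n^{1/3}$. It follows that
\begin{equation}\label{params}
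\gamma\sigma\to\infty,\qquad k\Lambda=o(1),\qquad \ell\Lambda=o(\sigma),\qquad \eta\le d^{-4k}.
\end{equation}

\begin{lemma}\label{spread}
There is $p'=(1+o(1))p$ such that $\Prob[S\subseteq G]\le(p')^{|S|}$ for every set $S$ of at most $kd$ edges.
\end{lemma}

\begin{proof}
Let $|S|\le kd$ and $e\notin S$, and consider a factor containing $S\cup\{e\}$. The end edges of a detour of $e$ are blue, so they are not in $S$. By Lemma \ref{detour} and \eqref{params}, the detours that avoid $S$ and for which $\bar\omega$ repeats no edge have total weight $1-o(1)$. Switching along them gives
\[
(1-o(1))(1-p)\,\Prob[S\subseteq G,\ e\in G]\le(1+\eta)\,p\,\Prob[S\subseteq G,\ e\notin G].
\]
Hence $\Prob[e\in G\mid S\subseteq G]\le(1+o(1))p$ whenever the condition has positive probability. Induction on $|S|$ completes the proof.
\end{proof}

\section{Contribution of Walks}\label{contribution}

Let $F$ be a connected subgraph of $H$ with vertex set $U$ and $1\le m\le k$ edges, and give each edge a multiplicity $m_e\ge1$. Let $F_1$ be the set of \emph{single} edges, those with $m_e=1$. Denote the degrees of $u$ in $F$ and in $F_1$ by $j_u$ and $i_u$. Let $W\subseteq U$ be a nonempty set containing every vertex with $j_u\ge3$, and put $h=\sum_{u\in W}j_u$.

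\begin{proposition}\label{moment}
With $\delta=\sqrt\gamma/16$,
\[
\Big|\E\prod_{e\in F}X_e^{m_e}\Big|\le\exp(5\eps m)\,(C/\delta)^h\,\kappa^m\sigma^{-|F_1|}\prod_{u\in W}j_u^{i_u/2}.
\]
If $m=O(1)$, this also holds with $\delta=1$.
\end{proposition}

To prove this, we first assign to each single edge the factor that it should gain. Let $j_u^*=j_u$ for $u\in W$, and $j_u^*=1$ otherwise. Call an edge of $F$ \emph{plain} if it has no endpoint in $W$; at most $h$ edges are not plain. For $e=uv\in F_1$ put
\[
z_e=\sigma/\eps\quad\text{if $e$ is plain},\qquad z_e=\delta\sigma/\sqrt{j_u^*j_v^*}\quad\text{otherwise}.
\]
Call $e$ \emph{active} if $z_e\ge1$, and let $F_0$ be the set of active edges. All plain single edges are active. Define $Z\in\mathbb R^n$ by $Z_u=\sum_{e\in F_0,\,e\ni u}z_e$.

If $u\in W$ meets an active edge, then $j_u\le\delta^2\sigma^2$ and $Z_u\le\delta\sigma\sqrt{j_u}$. If $u\notin W$, then $Z_u\le2\sigma/\eps$. In both cases of the proposition we get, using $\gamma\sigma\to\infty$,
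\begin{equation}\label{Z}
\begin{gathered}
\|Z\|_\infty\le\frac{\gamma d}{256},\qquad\|Z\|_1\le Cm\sigma,\qquad\|Z\|_2^2\le Cm\sigma^2,\\
\sum_{u\in W}Z_u^2\le h\sigma^2,\qquad\sum_{e\in F_0,\,e\ni u}z_e^2\le C\sigma^2\quad\text{for all }u.
\end{gathered}
\end{equation}

\subsection{Cancellation}

A \emph{system} is a choice of a detour $\omega_e$ for each $e\in F_0$, and its weight is $\prod_e\mu(\omega_e)$. A \emph{joint} is a vertex $u\notin W$ that meets two active edges $e,e'$. A system is \emph{admissible} if, at each joint $u$, the edges $e,e'$ and the end edges at $u$ of $\omega_e,\omega_{e'}$ are four distinct edges. By Lemma \ref{detour}(a), the admissible systems have total weight $(1+O(k\eta))\prod_uw_u$, where the product is over the joints and
\[
w_u=\begin{cases}1-1/b&\text{if $e,e'$ are both red},\\ 1-1/d&\text{if $e,e'$ are both blue},\\ (1-1/b)(1-1/d)&\text{otherwise}.\end{cases}
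\]
Let $\chi_e$ be the sign of $X_e$ and $\chi_I=\prod_{e\in I}\chi_e$. Expand $w_u^{-1}=\sum_{I\subseteq\{e,e'\}}q_{|I|}\chi_I$. Since $1/d+1/b=1/\sigma^2$, the coefficients are
\begin{equation}\label{q}
q_0=1+O(d^{-1}),\qquad q_1=O(d^{-1}),\qquad q_2=-\frac1{4\sigma^2}+O(d^{-2}).
\end{equation}
Put $\Psi=\prod_{e\in F}|X_e|^{m_e}$. Multiplying by the total weight of admissible systems and dividing by $\prod_uw_u$, we obtain
\begin{equation}\label{expand}
\E\prod_{e\in F}X_e^{m_e}=\sum_{(I_u)}\prod_uq_{|I_u|}\;\E\Big[\prod_{e\in F}X_e^{m_e}\prod_u\chi_{I_u}\sum_{\text{admissible}}\ \prod_{e\in F_0}\mu(\omega_e)\Big]+O(k\eta)\,\E\Psi .
\end{equation}

Fix $(I_u)$, and let $Y$ be the set of active edges that lie in no $I_u$. An active edge $e$ is \emph{switchable} in a system if $\bar\omega_e$ repeats no edge, contains no other edge of $F$, and shares no edge with any other $\bar\omega_{e'}$. Otherwise $e$ is \emph{blocked}.

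Consider the pairs consisting of a factor and an admissible system in which some edge of $Y$ is switchable. Switch along $\bar\omega_e$ for the first such $e$, in a fixed order of the edges. The other detours keep their colours and weights, and the other edges of $F$ keep their colours. Admissibility and switchability do not depend on colours. So this operation is an involution, and by Lemma \ref{detour}(d) it reverses the sign of the summand in \eqref{expand}. All these pairs therefore cancel.

Let $\beta_Y(G)$ be the total weight of the admissible systems in which every edge of $Y$ is blocked. We have shown that
\begin{equation}\label{cancel}
\Big|\E\prod_{e\in F}X_e^{m_e}\Big|\le\sum_{(I_u)}\prod_u|q_{|I_u|}|\;\E[\Psi\beta_Y]+Ck\eta\,\E\Psi .
\end{equation}

\subsection{Blocked Edges}

\begin{lemma}\label{blocked}
For every $d$-factor $G$ and every $Y\subseteq F_0$,
\[
\beta_Y(G)\prod_{e\in Y}z_e\le\exp\big(o(m)+Ch+C\langle Z,A_GZ\rangle/d^2\big).
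\]
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to stars.}
Call $e\in F_0$ \emph{faulty} if $\bar\omega_e$ repeats an edge or contains an edge of $F\setminus F_0$. Say that distinct $e,e'\in F_0$ \emph{collide} if $\bar\omega_e$ and $\bar\omega_{e'}$ share an edge. A blocked edge is faulty or collides with another edge. Every graph without isolated vertices has a spanning forest of stars, each with at least one leaf. So if all of $Y$ is blocked, then $Y$ is covered by disjoint sets, each of which is a faulty singleton or a star of collisions.

Fix a centre $e$ and its detour $\omega$. For a step $f$ of $\bar\omega$ and an active edge $e'\ne e$, let $\pi(f,e')$ be the total weight of the detours $\omega_{e'}$ for which $\bar\omega_{e'}$ contains $f$ in a way that admissibility does not forbid. Put
\[
\Pi(\omega)=\prod_{f\in\bar\omega}\ \prod_{e'\ne e}\big(1+z_{e'}\pi(f,e')\big),\qquad S_e=\sum_\omega\mu(\omega)(\Pi(\omega)-1).
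\]
Given $\omega$, the leaves choose their detours independently. The sum over nonempty leaf sets of their weight, with a factor $z_{e'}$ for each leaf $e'$, is therefore at most $\Pi(\omega)-1$. Different stars and singletons involve different detours, and $z_e\ge1$ on $F_0$. A union bound over the covers gives
\begin{equation}\label{stars}
\beta_Y(G)\prod_{e\in Y}z_e\le(1+\eta)^m\prod_{e\in F_0}\big(1+z_e\,\mu(e\text{ is faulty})+z_eS_e\big).
\end{equation}
For $e=uv$, Lemma \ref{detour} gives
\[
\mu(e\text{ is faulty})\le C(\ell+k)\Lambda/d+2(j_u+j_v)/d .
\]
By \eqref{params}, $z_e$ times this is $o(1)$ if $e$ is plain. Otherwise it is $O(1)$, since $z_ej_u\le\delta\sigma\sqrt{j_u}\le d$ for $u\in W$. So the faulty terms sum to at most $o(m)+Ch$.

Now put $x_u=\one_{u\in W}Z_u/d+(A_GZ)_u/d^2\le1$. We will show that
\begin{equation}\label{Se}
S_e\le C(x_u+x_v)+o(1/\sigma)\qquad\text{for }e=uv\in F_0 .
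\end{equation}
This implies the lemma, because $z_e\le C\sigma$ and, by \eqref{Z},
\[
\sum_{uv\in F_0}z_{uv}(x_u+x_v)=\sum_uZ_ux_u\le h+\langle Z,A_GZ\rangle/d^2 .
\]

\emph{Step 2: a potential on the edges.}
An edge $f$ can occur in $\bar\omega_{e'}$ as $e'$ itself, as an end edge, or as an inner edge. Accordingly, for an edge $f=xy$ whose colour has degree $c$, define
\[
V_0(f)=z_f\one_{f\in F_0},\qquad V_1(f)=\frac{2(Z_x+Z_y)}c,\qquad V_2(f)=\sum_{e'\in F_0}z_{e'}\psi_{e'}(f),
\]
and $V=3(V_0+V_1+V_2)$. We have $V_1\le\gamma/64$ and $V_2\le Ck\sigma\Lambda/d=o(1/\sigma)=o(\gamma)$. Therefore
\begin{equation}\label{pot}
\prod_{e'\ne e}\big(1+z_{e'}\pi(f,e')\big)\le\big(1+(1+\eta)V_0(f)\big)\exp\big(V_1(f)+V_2(f)\big)\le1+V(f).
\end{equation}

Let $T_V$ have entries $T(x,y)(1+V(xy))$, and let $\zeta$ be the vector of row sums of $T_V-T$. We claim that, for either colour,
\begin{equation}\label{zeta}
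\|\zeta\|_\infty\le\gamma/16,\qquad\|\zeta\|_1\le C\ell k/\sigma,\qquad\|\zeta\|_2\le C\sqrt{k/c}.
\end{equation}
Indeed, the contributions of $V_0$ and $V_1$ to $\zeta/3$ are at most $Z/c$ and $2(Z+TZ)/c$ entrywise, and \eqref{Z} applies to them. The contribution of $V_2$ has entries $o(\gamma)$. By Lemma \ref{detour}(b), its $\ell_1$-norm is at most $2\|V_2\|_1/c\le C\ell k/\sigma$, and its $\ell_2$-norm is at most
\[
\sqrt{2/c}\,\|V_2\|_2\le Cc^{-1/2}k\sigma\sqrt{\Lambda/d}\le C\sqrt{k/c}.
\]

\emph{Step 3: the steps near the centre.}
Let $T$ be the matrix of the colour of $e=uv$. At $e$ and at the end edges of $\omega$, admissibility improves \eqref{pot}. Indeed, if $u\notin W$ meets an active edge $e'\ne e$, then $u$ is a joint. In that case neither $e'$ nor its end edge at $u$ may coincide with $e$ or with the end edge of $\omega$ at $u$. So the factor of $\Pi(\omega)$ at $e$ is at most $1+C(x_u+x_v)+o(1/\sigma)$. The factor at an end edge $f=uy$ is at most $1+\widetilde V(f)$, where
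\[
\widetilde V(f)=3\Big(\one_{u\in W}\big(V_0(f)+2Z_u/c'\big)+2Z_y/c'+V_2(f)\Big).
\]

Define $a_0(y)=T'(u,y)(1+\widetilde V(uy))$. The sum $\sum_yT'(u,y)Z_y/c'$ equals $(A_GZ)_u/d^2$ if $T'=R$, and is at most $Ck\sigma/D^2=o(1/\sigma)$ if $T'=B$. With the last bound in \eqref{Z}, this gives
\[
\|a_0\|_1\le1+Cx_u+o(1/\sigma),\qquad\|a_0\|_2\le C/\sqrt{c'} .
\]

Next let $a_1=T_Va_0$. By \eqref{zeta},
\[
\|a_1\|_1=\|a_0\|_1+\langle\zeta,a_0\rangle\le\|a_0\|_1+C\sqrt{k/(dD)}=\|a_0\|_1+o(1/\sigma).
\]
Moreover $\|a_1\|_2\le C/\sqrt D$. If $c'=b$, this holds because $\|T_V\|\le2$. If $c=b$, then $T_V\le2B+3V_0/b$ entrywise, where $V_0$ is viewed as a symmetric matrix with row sums at most $d$. In that case $\|a_1\|_2\le2\|a_0\|_1/\sqrt b+3(d/b)\|a_0\|_2\le C/\sqrt D$.

Put $a=T'_Va_1$. By \eqref{zeta} again, it satisfies the same two bounds as $a_1$. Let $a'$ be the analogue of $a_1$ at $v$. The vectors $a,a'$ are nonnegative and supported on the side of $v$. With $K_V=(I+T_VT'_V)/2$, the decomposition \eqref{total} gives
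\begin{equation}\label{bridge}
\sum_\omega\mu(\omega)\Pi(\omega)\le\big(1+C(x_u+x_v)+o(1/\sigma)\big)\,n_0\langle a,K_V^{3\ell}a'\rangle .
\end{equation}

\emph{Step 4: the middle of the detour.}
Restrict all vectors to the side of $v$, so that $J=\one\one^{\mathsf T}/n_0$, and let $N=K_V-J$. By \eqref{zeta}, $\|K_V-K\|\le\gamma/8$, so $\|N\|\le1-\gamma/8$. Let $\zeta,\zeta'$ be the row sum vectors for $T,T'$. Then $N\one=(\zeta+T_V\zeta')/2$ and $N^{\mathsf T}\one=(\zeta'+T'_V\zeta)/2$. Both vectors have $\ell_1$-norm at most $C\ell k/\sigma$ and $\ell_2$-norm at most $C\sqrt{k/d}$. Hence
\[
\sum_{s\ge0}|\langle a,N^s\one\rangle|\le\|a\|_1+C\gamma^{-1}\sqrt{k/(dD)}=\|a\|_1+o(1/\sigma),
\]
and likewise for $\sum_s|\langle\one,N^sa'\rangle|$. Also
\[
\tau:=\frac1{n_0}\sum_{t\ge1}|\langle\one,N^t\one\rangle|\le\frac Cn\Big(\frac{\ell k}\sigma+\frac k{\gamma d}\Big)\le\frac{C\ell k}{\sigma n},
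\]
so $\ell\tau=o(1/\sigma)$.

Expand $(J+N)^{3\ell}$ into words. A word containing $J$ is determined by its initial and final runs of $N$, together with the positions and lengths of its interior runs. An interior run of length $t$ contributes the scalar $\langle\one,N^t\one\rangle/n_0$. Thus
\[
n_0\langle a,K_V^{3\ell}a'\rangle\le\big(\|a\|_1+o(1/\sigma)\big)\big(\|a'\|_1+o(1/\sigma)\big)(1+\tau)^{3\ell}+Cn\|N\|^{3\ell}.
\]
The last term is at most $C\eta$, so the right side is at most $1+C(x_u+x_v)+o(1/\sigma)$. Inserting this into \eqref{bridge} and subtracting $\sum_\omega\mu(\omega)\ge1-\eta$ proves \eqref{Se}.
\end{proof}

\subsection{Proof of Proposition \ref{moment}}

We first average Lemma \ref{blocked} over $G$. Write $\langle Z,A_GZ\rangle/d^2=\sum_ft_f\one_{f\in G}$, where $t_{xy}=2Z_xZ_y/d^2\le1$. A plain edge of $F$ has $t_f=O(1/d)$, so the edges of $F$ contribute at most $o(m)+h$. For the other edges of $H[U]$ we use $\exp(Ct_f\one_{f\in G})\le1+C't_f\one_{f\in G}$, with $C'$ depending only on $C$. For the edges of $F$ we use
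\[
|X_e|=p+(1-2p)\one_{e\in G},\qquad |X_e|^{m_e}\le p^2+(1-2p)\one_{e\in G}\quad(m_e\ge2).
\]
The product of these bounds is a multilinear polynomial, with nonnegative coefficients, in the edge indicators of $H[U]$. Since $|U|\le2k$, at most $kd$ of these edges are red. By Lemma \ref{spread}, the expectation of the polynomial is at most its value when every indicator is replaced by $p'$. The two displayed factors then become $(2+o(1))\kappa$ and $(1+o(1))\kappa$, and $p'\sum_ft_f\le Cm^2/D=o(m)$. Therefore
\begin{equation}\label{avg}
\E[\Psi\beta_Y]\le\exp(o(m))\,C^h\,2^{|F_1|}\kappa^m\prod_{e\in Y}z_e^{-1}.
\end{equation}
The same argument gives $\E\Psi\le3^m\kappa^m$. By \eqref{params}, the last term of \eqref{cancel} is thus at most $\kappa^m\sigma^{-m}$, which we can absorb.

It remains to sum over $(I_u)$. Let $\alpha=1/(2\sigma)$. By \eqref{q},
\[
|q_0|\le1+\eps,\qquad|q_1|\le\eps\alpha,\qquad|q_2|\le(1+\eps)\alpha^2 .
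\]
Transfer one factor $\alpha$ from the joint $u$ to each edge of $I_u$. An active edge now carries $z_e^{-1}$, $\alpha$ or $\alpha^2$, according as it lies in zero, one or two of the sets $I_u$. Extract the factor $\alpha$ from each plain active edge, and the factor $\alpha\sqrt{j_u^*j_v^*}/(\eps\delta)$ from each other active edge $uv$. Record at each end of an active edge whether it belongs to the corresponding set $I_u$. As functions of these records, the remaining weights of an edge and of a joint are at most the entries of
\[
\begin{pmatrix}2\eps&1\\1&2\eps\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}1+\eps&\eps\\\eps&1+\eps\end{pmatrix},
\]
respectively. The joints link the active edges into chains. No chain closes up through joints alone, since $F$ is connected and $W\ne\emptyset$. So the sum along a chain is at most an entry of a product of these matrices, whose row sums are $1+2\eps$. Hence
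\[
\sum_{(I_u)}\prod_u|q_{|I_u|}|\prod_{e\in Y}z_e^{-1}\le(1+2\eps)^{2m}(2\sigma)^{-|F_0|}\prod_{\substack{uv\in F_0\\ \text{not plain}}}\frac{\sqrt{j_u^*j_v^*}}{\eps\delta}.
\]
Each inactive single edge $uv$ is not plain and satisfies $2\le2\sqrt{j_u^*j_v^*}/(\delta\sigma)$. Finally, $\prod_{uv\in F_1}\sqrt{j_u^*j_v^*}=\prod_{u\in W}j_u^{i_u/2}$. Combining these facts with \eqref{cancel} and \eqref{avg} proves the proposition. \qed

\section{Enumeration of Walks}\label{enumeration}

For a walk $\Gamma$ in $H$, let $M_\Gamma$ be the expectation of the product of the entries $X_e$ along $\Gamma$. Let $\mathcal W$ be the set of closed walks $(v_0,\dots,v_k=v_0)$ in $H$ with $v_{i-1}\ne v_{i+1}$ for $0<i<k$, $i\ne k/2$. The square of an entry of $\mathcal N^{k/2}$ in row $(y,v_0)$ is a sum over pairs of nonbacktracking walks from $v_0$ with the same last edge. Following one walk forwards and the other backwards gives a member of $\mathcal W$. There are $n$ choices of $y$, so
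\begin{equation}\label{frob}
\E\|\mathcal N^{k/2}\|_F^2\le n\sum_{\Gamma\in\mathcal W}|M_\Gamma| .
\end{equation}

As in \cite{Fri91,BBK}, we suppress vertices of degree two. For $\Gamma\in\mathcal W$, let $F$ be the graph of its edges with their multiplicities, and let $W=\{v_0,v_{k/2}\}\cup\{u:j_u\ge3\}$. Every other vertex has degree exactly two. Thus $F$ splits into $s=h/2$ \emph{threads}, which are paths or cycles with their ends in $W$ and their interior outside $W$. The walk $\Gamma$ is a sequence of complete traversals of threads.

Put $r=|W|$ and $g=m-|U|+1=s-r+1$. All but at most two vertices of $W$ have degree at least three, so $2s\ge3r-4$ and
\begin{equation}\label{genus}
g\ge(s-1)/3 .
\end{equation}
Let $x=\sum_e\max(m_e-2,0)$, so that $k=2m-|F_1|+x$. Since $\kappa=\sigma^2/D$, Proposition \ref{moment} gives
\begin{equation}\label{onewalk}
|M_\Gamma|\le\exp(5\eps k)\,(C/\gamma)^s\sigma^kD^{-m}\,\Phi(\Gamma),\qquad\text{where }\Phi(\Gamma)=\sigma^{-x}\prod_{u\in W}j_u^{i_u/2}.
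\end{equation}

\begin{lemma}\label{walks}
Let $\Theta(s)=1$ for $s\le d/36$, and $\Theta(s)=Cs/d$ otherwise. For each pair $(F,W)$, the sum of $\Phi(\Gamma)$ over the walks giving this pair is at most $k^2\,4^{s+1}\Theta(s)^k\prod_{u\in W}j_u^{j_u}$.
\end{lemma}

\begin{proof}
Consider a thread of length $t$ with ends $u,v$. Give its first and second traversals the weight $(j_uj_v)^{-1/2}$, and each later traversal the weight $\sigma^{-t}$. Then $\Phi(\Gamma)$ equals $\prod_{u\in W}j_u^{j_u}$ times the product of the weights of all traversals.

Define symmetric matrices $P_1,P_2$ on $W$ by summing the two kinds of weights over the oriented threads from $u$ to $v$. The positive vector $(\sqrt{j_u})$ is fixed by $P_1$, so $\|P_1\|=1$. The threads of length one form a simple graph with at most $s$ edges, and all other threads have length at least two. So $\|P_2\|\le y+y^2$, where $y=\sqrt{2s}/\sigma$.

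The sum over $\Gamma$ of the product of weights is at most the sum of the traces of all words in $P_1,P_2$ that have length between $1$ and $k$ and at most $2s$ letters $P_1$. If $s\le d/36$, then $\|P_2\|\le1/2$, and this is at most
\[
r\sum_{i\le2s}\sum_{j\ge0}\binom{i+j}i2^{-j}\le r\,4^{s+1}.
\]
Otherwise it is at most $rk(1+\|P_2\|)^k\le rk(Cs/d)^k$. Finally, $r\le k$.
\end{proof}

\begin{lemma}\label{graphs}
For given $s$ and $r$, the sum of $D^{-m}\prod_{u\in W}j_u^{j_u}$ over all pairs $(F,W)$ is at most $nC^s\binom ks(s/D)^g$.
\end{lemma}

\begin{proof}
Order the vertices of $W$, and order the thread ends at each of them. There are $r!\prod j_u!$ ways to do so. The resulting ordered object is determined by four pieces of data:
\begin{itemize}
\item the sequence $(j_u)$, with at most $4^s$ choices;
\item the pairing of the $2s$ thread ends, with at most $(2s)^s$ choices;
\item the lengths of the threads, with at most $\binom ks$ choices;
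\item the embedding in $H$, with at most $nD^{|U|-1}=nD^{m-g}$ choices.
\end{itemize}
Now use $\prod j_u^{j_u}\le\exp(2s)\prod j_u!$ and $1/r!\le\exp(s)s^{-r}$, and note that $s-r\le g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trace}]
As $s\le k<D$, \eqref{genus} gives $(s/D)^g\le D(s/D)^{s/3}$. Combining \eqref{frob}, \eqref{onewalk} and the two lemmas,
\[
\E\|\mathcal N^{k/2}\|_F^2\le n^{O(1)}\exp(5\eps k)\,\sigma^k\sum_{s=1}^k\binom ks\Big(\frac C\gamma\Big(\frac sD\Big)^{1/3}\Big)^s\Theta(s)^k .
\]
The terms with $s\le d/36$ sum to at most $(1+C\gamma^{-1}(k/D)^{1/3})^k$, which is $\exp(o(k))$ because $k\ll\gamma^3D$.

For $s=td$ with $t>1/36$, the term is at most $\exp\big(k\log(Ct/\gamma)-\frac s3\log(D/s)\big)$. We have
\[
s\log(D/s)\ge\tfrac16\sqrt t\,d\log(D/d)\gg\gamma^{-3}k\sqrt t .
\]
The first inequality is immediate for $t\le1$. For $t\ge1$ it holds because $\sqrt s\log(D/s)$ is increasing for $s\le D\exp(-2)$. So each of these terms is at most $1$.

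Since $n^{O(1)}=\exp(o(k))$, the expectation is at most $\exp(5\eps k+o(k))\sigma^k$. As $\eps$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The hypothesis allows us to choose $k$ as in Theorem \ref{trace}. By Markov's inequality, $\rho(\mathcal N)\le(1+o(1))\sigma$ a.a.s. As $\sigma\to\infty$, \eqref{IB} gives $\|X\|\le(2+o(1))\sigma$ a.a.s.

For the lower bound, fix an integer $t\ge1$ and a vertex $u$. Call a closed walk a \emph{double tree} if its edges form a tree and each is traversed exactly twice. Write $(X^{2t})_{uu}=\Sigma_1+\Sigma_2$, where $\Sigma_1$ is the contribution of the double trees. The number of their shapes is the Catalan number $\mathrm{Cat}_t$. Each row of $X$ has squared norm $\sigma^2$, and the entries have absolute value at most $1$. Embedding a shape one vertex at a time therefore gives $\Sigma_1\ge\mathrm{Cat}_t(\sigma^2-t)^t$ for every factor.

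If a concatenation of two closed walks from $u$ is a double tree, then so is each of them. Hence $\E\Sigma_2^2\le\sum|M_\Gamma|$, where the sum is over the closed walks of length $4t$ from $u$ that are not double trees. These have $O_t(1)$ shapes, each with $g\ge1$ or $x\ge1$, and each with at most $D^{m-g}$ embeddings. By Proposition \ref{moment} with $W=U$ and $\delta=1$, a shape contributes $O_t(D^{-g}\sigma^{4t-x})=o(\sigma^{4t})$. So a.a.s.
\[
\|X\|^{2t}\ge(X^{2t})_{uu}\ge(\mathrm{Cat}_t-o(1))\sigma^{2t}.
\]
Since $\mathrm{Cat}_t^{1/2t}\to2$ as $t\to\infty$, we get $\|X\|\ge(2-o(1))\sigma$ a.a.s.

Finally, $X$ annihilates the trivial eigenvectors of $H$, and $A_G=pA_H+X$. Therefore $\big|\lambda(G)-\|X\|\big|\le p\lambda(H)$.
\end{proof}

\section{Sharpness of the Hypotheses}\label{examples}

\begin{proof}[Proof of Theorem \ref{sharp}(a)]
Put $r=\lceil4\sqrt d\rceil+1$ and $m=\binom r2\le9d$. The indicator vector of a red $r$-clique shows that $\|X\|\ge(r-1)(1-p)\ge2\sqrt2\,\sigma$. So it suffices to show that the set $\mathcal E_0$ of factors containing none of the given cliques has probability $o(1)$.

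We use Lemma \ref{detour} with $\ell=\lceil20\gamma^{-1}\log n\rceil$. The hypotheses give $D=n^{o(1)}$, so $\Lambda=O(1/D)$. Fix one of the cliques, with edges $f_1,\dots,f_m$. Let $\mathcal E_j$ consist of the factors that contain $f_1,\dots,f_j$ and differ from a member of $\mathcal E_0$ in at most $7\ell j$ edges.

A member of $\mathcal E_{j-1}$ in which $f_j$ is red belongs to $\mathcal E_j$. If $f_j$ is blue, its detours that meet the clique or repeat an edge have total weight $O(r/d+(r^2+\ell)\Lambda/d)=o(1)$. Switching along any other detour leads to $\mathcal E_j$. By Lemma \ref{detour}(d), the number of members of $\mathcal E_{j-1}$ with $f_j$ blue is at most $2|\mathcal E_j|(1-p)/p$. Thus $|\mathcal E_j|\ge(p/2)|\mathcal E_{j-1}|$, and
\[
|\mathcal E_m|\ge p^{2m}|\mathcal E_0|\ge n^{-0.9}|\mathcal E_0| .
\]
A factor within $7\ell m$ edges of $\mathcal E_0$ contains at most $7\ell m$ of the cliques. So each factor lies in $\mathcal E_m$ for at most $7\ell m=n^{o(1)}$ choices of the clique. Summing over the cliques gives $n^{0.1-o(1)}\,\Prob[\mathcal E_0]\le n^{o(1)}$, as required.

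For the existence of hosts, take a large connected bipartite cubic graph whose second eigenvalue is at most $2.9$. Replace each vertex by $K_s$ and each edge by $K_{s,s}$. The result has degree $D=4s-1$ and contains $n/s$ disjoint copies of $K_s$, where $s\ge r$. Its eigenvalues are $-1$ and $s\lambda+s-1$, with $\lambda$ ranging over the eigenvalues of the cubic graph. So $\gamma$ is bounded below. It has a spanning $3s$-regular bipartite subgraph, and hence a $d$-factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(b)]
Start with one vertex at level $0$. For each vertex $w$ at a level $i<10$, add a \emph{twin} $w'$, which has no level, and $D-2$ \emph{children} at level $i+1$. Join each child to both $w$ and $w'$. All degrees are now even and at most $D$. While some vertex has degree less than $D$, take a new copy of $K_{D+1}$, delete an edge $yz$ from it, and join $y$ and $z$ to that vertex. The result $H$ is connected and $D$-regular, and has at most $D^{13}$ vertices. By Petersen's theorem it decomposes into $2$-factors, so it has $d$-factors.

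Let $G$ be any $d$-factor. All its degrees are even, so it meets every edge cut in an even number of edges. For a child $y$ of $w$, the pair $\{yw,yw'\}$ is an edge cut. Hence $X_{yw}=X_{yw'}$.

Put $s_w^2=\sum_yX_{yw}^2\ge\sigma^2-2$, where the sum is over the children of $w$. Define a vector $\varphi$, equal to $1$ at level $0$ and to $0$ on the copies of $K_{D+1}$, by
\[
\varphi(w')=\varphi(w)/2,\qquad\varphi(y)=\varphi(w)X_{yw}/s_w .
\]
Each of the eleven levels has squared norm $1$, so $\|\varphi\|_2^2=11+10/4=13.5$. Also
\[
\langle\varphi,X\varphi\rangle=\sum_w3s_w\varphi(w)^2\ge30\sqrt{\sigma^2-2},
\]
where $w$ ranges over levels $0$ to $9$. Thus $\|X\|\ge2.2\,\sigma$ for large $d$. When $D=2d$, the map $G\mapsto H\setminus G$ permutes the $d$-factors, so $\E A_G=A_H/2=pA_H$.
\end{proof}

\end{document}
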